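# Gal's formula beyond the Euler characteristic: rationality and growth of Betti numbers for configuration spaces of complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gal proved that the Euler characteristics of the configuration spaces of a finite simplicial complex have a rational generating function, given by a product over links. We prove that rationality holds for each Betti number of the unordered configuration spaces separately, for every finite complex and every field. For a connected complex with a local cut vertex, each Betti number is eventually a polynomial in the number of particles. We determine the order of growth from the links and give a product formula for the leading term. This extends the theorems of An, Drummond-Cole and Knudsen from graphs to all dimensions, and characterizes the complexes whose rational Betti numbers stabilize.

## 1. Introduction

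Let $F_n(Y)$ and $B_n(Y)=F_n(Y)/S_n$ be the ordered and unordered configuration spaces of $Y$. Put $B(Y)=\bigsqcup_{n\ge0}B_n(Y)$ and call $n$ the *weight*. Homology has coefficients in a field $k$. Write
$$P_Y(s,t)=\sum_iP_{Y,i}(t)\,s^i=\sum_{i,n}b_i(B_nY)\,s^it^n .$$
Then $P_{Y\sqcup Y'}=P_YP_{Y'}$.

Let $X$ be a finite simplicial complex. For a simplex $\sigma$, let $d_\sigma$ be its dimension and $L_\sigma$ its link. Since $\chi(F_nX)=n!\,\chi(B_nX)$, Gal's theorem [Ga, Theorem 2] reads
$$P_X(-1,t)=\prod_\sigma\bigl(1+(-1)^{d_\sigma}(1-\chi L_\sigma)t\bigr)^{(-1)^{d_\sigma}}.\tag{1}$$

### 1.1. Previous results

* Baryshnikov [Ba] extended (1) to configurations in which some collisions are allowed. Hainaut [Ha] extended it to stratified spaces and constructible coefficients, with an equivariant version. These results concern Euler characteristics.
* For connected manifolds, Betti numbers stabilize in the open case [Mc, Se] and in characteristic zero [Ch, RW]. In characteristic $p$ they are eventually periodic [Na, CP], with period dividing $p$ [KM].
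* Tosteson [To] proved finite generation of the cohomology FI-modules for connected complexes *without local cut points*. This gives stability in characteristic zero and, by [Na], periodicity in characteristic $p$.
* For *graphs*, An, Drummond-Cole and Knudsen proved eventual polynomiality and found the degree [ADK2] and the leading coefficient [ADK3], following Ramos's work on trees [Ra]. They asked whether their stabilization maps have analogues for higher-dimensional cells [ADK2, §1.5].

These results on Betti numbers do not cover complexes of dimension at least two with local cut points, such as $S^2\vee S^2$.

### 1.2. Results

Let $CL_\sigma$ be the open cone on $L_\sigma$, with apex $o$; it is a point if $L_\sigma$ is empty. Put
$$h_\sigma(s)=\sum_i\dim H_i(CL_\sigma,CL_\sigma-o)\,s^i .$$
Let $E_m=F_m(\mathbb R^{d_\sigma})\times_{S_m}(CL_\sigma)^m$, and let $E_m'$ be the subspace where some label differs from $o$. Define
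$$G_\sigma(s,t)=\sum_{i,m}\dim H_i(E_m,E'_m)\,s^it^m .$$
For a vertex, $G_\sigma=1+h_\sigma t$. For an edge, $G_\sigma=(1-h_\sigma t)^{-1}$. In general $G_\sigma$ is given by F. Cohen's calculation [Co]. In characteristic zero and for $d=d_\sigma\ge2$, it is the Poincaré series of the free graded-commutative algebra on
$$\Sigma^{1-d}\,\mathrm{FreeLie}\bigl(\Sigma^{d-1}H_*(CL_\sigma,CL_\sigma-o)\bigr).\tag{2}$$

**Theorem 1.** *There is a series $Q_X(s,t)$ with nonnegative integer coefficients such that*
$$P_X(s,t)+(1+s)\,Q_X(s,t)=\prod_\sigma G_\sigma(s,t).$$
*At $s=-1$ this is Gal's formula (1), factor by factor.*

Call a vertex a *local cut vertex* if its link has at least two components.

**Theorem 2 (rationality in each degree).** *Let $X$ be connected and fix $i$.*

*(a) If $X$ has a local cut vertex, then over every field $b_i(B_nX)$ is a polynomial in $n$ for large $n$.*

*(b) Otherwise $b_i(B_nX)$ is eventually constant in characteristic $0$, and eventually periodic with period dividing $p$ in characteristic $p$.*

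*Hence, for every finite complex and every field, each $P_{X,i}(t)$ is a rational function. Its poles lie at $t=1$ in characteristic $0$, and at $p$-th roots of unity in characteristic $p$.*

For a local cut vertex $v$, write
$$q_v(s)=h_v(s)-s=\kappa_v\,s^{\gamma(v)}+\text{higher terms},\qquad \kappa_v>0,$$
with $\gamma(v)=\infty$ if $q_v=0$. Thus $\gamma(v)\ge1$. Call $v$ *essential* if $q_v\ne0$, that is, if $L_v$ does not have the homology of two points.

For a set $W$ of local cut vertices, put $\gamma(W)=\sum_{v\in W}\gamma(v)$, and let $c(W)$ be the number of components of $X-W$. Call $W$ *reduced* if each of its vertices is adjacent to at least two components of $X-W$. Define
$$\Delta_i=\max\{c(W):\gamma(W)\le i\},$$
$$\mathcal W_i=\{W\text{ reduced}:\gamma(W)\le i,\ c(W)=\Delta_i\}.$$

**Theorem 3 (growth and leading term).** *Let $X$ be connected. If $\Delta_i=1$, then $b_i(B_nX)$ is bounded in $n$.*

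*Suppose $\Delta=\Delta_i\ge2$. For $W\in\mathcal W_i$, each component $Y$ of $X-W$, and $r\le i-\gamma(W)$, the number $b_r(B_nY)$ is eventually a constant $\beta_r(Y)$. Moreover*
$$b_i(B_nX)=C_i\,\frac{n^{\Delta-1}}{(\Delta-1)!}+O(n^{\Delta-2}),$$
$$C_i=[s^i]\sum_{W\in\mathcal W_i}\ \prod_{v\in W}q_v(s)\prod_{Y\in\pi_0(X-W)}\Bigl(\sum_{r\le i-\gamma(W)}\beta_r(Y)s^r\Bigr).\tag{3}$$
*If $\Delta_i>\Delta_{i-1}$, this becomes*
$$C_i=\sum_{W\in\mathcal W_i}\prod_{v\in W}\kappa_v>0.\tag{4}$$
*In all cases, if $X$ is not a point, $\sum_{r\le i}b_r(B_nX)$ has exact order of growth $n^{\Delta_i-1}$.*

**Corollary 4.** *Let $X$ be connected and $k=\mathbb Q$. The sequence $b_i(B_nX)$ is eventually constant for every $i$ if and only if no set of essential vertices disconnects $X$.*

In a graph, an essential vertex has $\gamma(v)=1$ and $\kappa_v=\deg v-2$, so (4) is the formula of [ADK3]. For $S^2\vee S^2$ over $\mathbb Q$, the wedge point has $q_v=2s^2$ and both components are planes. So $C_i=[s^i]\,2s^2(1+s)^2$. Thus $b_2,b_3,b_4$ are $2n,4n,2n$ up to bounded errors, and every other Betti number is eventually constant.

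Theorem 2 cannot be strengthened to rationality in both variables.

**Proposition 5.** *For $k=\mathbb Q$ there is a finite complex $X$ such that $P_X(s,t)$ is transcendental over $\mathbb C(s,t)$.*

### 1.3. What is new

The main new results are Theorem 2(a), Theorem 3 and Corollary 4 in dimensions at least two. In Theorem 2(b), only the bound $p$ on the period for singular complexes is claimed as new. Theorem 1 uses a standard kind of filtration, as in [BCT], which we also need for the other proofs.

Our chain model generalizes the reduced Świątkowski complex [Sw, ADK1]. The idea of studying a closed manifold by puncturing it appears in [RW, CP], and chain-level stabilization maps for closed manifolds appear in [Hi]. The numbers $\Delta_i$ are weighted versions of Ramos's invariants, and reduced sets correspond to the well-separating sets of [ADK2].

The difficulty in higher dimensions is that adding a particle near a vertex does not commute with the differential of the chain model. The new ingredient is a relation that holds at a local cut vertex (Lemma 5.1(c)). It yields corrected stabilization operators of every weight $N\ge2$. These operators need not commute, but they commute on an associated graded module, and this suffices.

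## 2. Removing a stratum

Let $Y$ be a metric space. Let $\Sigma\subset Y$ be closed, with an open neighborhood identified with $\Sigma\times C$ so that $\Sigma=\Sigma\times\{o\}$. We use the following notation.

* $B^{\le m}\subset B(Y)$ is the open set of configurations with at most $m$ particles in $\Sigma$.
* $E_m=F_m(\Sigma)\times_{S_m}C^m$, an open subset of $B_m(Y)$, and $E_m'=E_m-B_m(\Sigma)$.
* $\Omega\subset E_m\times B(Y-\Sigma)$ is the open set of disjoint pairs.
* $Z=B_m(\Sigma)\times B(Y-\Sigma)\subset\Omega$.

**Lemma 2.1.** *Inclusion and union of configurations induce isomorphisms*
$$H_*(E_m,E_m')\otimes H_*(B(Y-\Sigma))\xleftarrow{\ \cong\ }H_*(\Omega,\Omega-Z)\xrightarrow{\ \cong\ }H_*(B^{\le m},B^{\le m-1}).$$

*Proof.* The left map is an isomorphism by excision and the Künneth theorem. Let $O\subset\Omega$ consist of the pairs $(e,\xi)$ in which every particle of $e$ is strictly closer to $\Sigma$ than every particle of $\xi$. This is an open neighborhood of $Z$. Union is an open embedding of $O$ in $B^{\le m}$, and it carries $Z$ onto the closed set $B^{\le m}-B^{\le m-1}$. Excision gives the right isomorphism. ∎

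*Proof of Theorem 1.* Remove the open simplices of $X$ one at a time, in order of increasing dimension. When $\sigma$ is about to be removed from the current space $Y$, it is closed in $Y$, and its open star $\sigma\times CL_\sigma$ lies in $Y$.

The pair $(E_m,E_m')$ is a bundle pair over $B_m(\mathbb R^{d_\sigma})$, which has the homotopy type of a finite complex. The homology of the fibre is $H_*(CL_\sigma,CL_\sigma-o)^{\otimes m}$. Hence:

* $H_*(E_m,E_m')$ is finite-dimensional;
* it vanishes in degrees less than $m$ if $\sigma$ is not maximal;
* its Euler characteristic is $\chi(B_m\mathbb R^{d_\sigma})(1-\chi L_\sigma)^m$.

The filtration $B^{\le m}$ is finite in each weight. By Lemma 2.1, its spectral sequence shows that $G_\sigma P_{Y-\sigma}-P_Y$ is $(1+s)$ times a series with nonnegative integer coefficients. Induction gives the stated identity, in which each coefficient of $t^n$ is a polynomial in $s$.

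Finally, $\chi(F_m\mathbb R^d)=\prod_{j=0}^{m-1}(1-(-1)^dj)$. Thus $\sum_m\chi(B_m\mathbb R^d)z^m$ is $1+z$ for even $d$ and $(1-z)^{-1}$ for odd $d$. So $G_\sigma(-1,t)$ is the factor in (1). ∎

## 3. Stabilization away from the vertices

The theorems are trivial for a point. In §§3–7, $X$ is connected and is not a point. Let $V$ be its vertex set, $U=X-V$ and $J=\pi_0(U)$.

Let $\lambda_v$ be the barycentric coordinate of $v$. The sets $\{2/3\le\lambda_v<1\}$ are pairwise disjoint. Identify each with $L_v\times[0,\infty)$, using radial projection and an increasing function of $\lambda_v$, called the *height at $v$*. Other points of $U$ have height $0$ at $v$, and $v$ itself has height $\infty$. For $\xi\in B(U)$, let $\eta_v(\xi)$ be the greatest height at $v$ of a particle of $\xi$, with $\eta_v(\emptyset)=0$.

A *branch at $v$* is a component $a$ of $L_v$. The set $a\times[0,\infty)$ lies in a single component $j(a)\in J$. For $z\in a$, the map
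$$\xi\longmapsto\xi\cup\{(z,\eta_v(\xi)+1)\}\tag{5}$$
induces an operator $x_a$ of weight one on $H_*(B(U))$, which depends only on $a$. These operators commute. For different vertices the maps themselves commute. For different points of one link, the heights of the two new particles can be interchanged by a homotopy.

**Lemma 3.1.** *Each $H_i(B(U))$ is finitely generated over the polynomial ring on the $x_a$. If $j(a)=j(b)$, then $x_a-x_b$ is nilpotent on $H_i(B(U))$.*

*Proof.* Let $\tau$ be a maximal simplex and $v$ a vertex of $\tau$. Let $\psi_{v,\tau}$ be the map (5) with $z$ the barycenter of the face opposite $v$. The new particle lies in the open simplex $\tau$. So these maps give commuting operators $x_{v,\tau}$ on $H_*(B(Y))$ whenever $Y\subset U$ contains all open maximal simplices.

Call a module over the polynomial ring on the $x_{v,\tau}$ *good* if it is finitely generated and every $x_{v,\tau}-x_{v',\tau}$ is nilpotent on it. Good modules are closed under subquotients and extensions.

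Remove the nonmaximal simplices from $U$ in order of increasing dimension. We show, by backward induction, that $H_i(B(Y))$ is good for every $i$ and every intermediate space $Y$.

The last space is the disjoint union of the open maximal simplices, and then $B(Y)=\prod_\tau B(\tau)$. After adjusting the height of the new particle, $\psi_{v,\tau}$ involves only the factor $B(\tau)$. Contracting toward the barycenter of $\tau$ does not increase heights. So $\psi_{v,\tau}$ is homotopic to the classical stabilization, which shrinks a configuration and adds a fixed particle outside the shrunken simplex.

This homotopy class is independent of $v$. Indeed, for $d_\tau\ge2$ the outside region is connected, and for $d_\tau=1$ every $B_n(\tau)$ is contractible. By classical stability [Mc, Se], the map $H_i(B_n\mathbb R^d)\to H_i(B_{n+1}\mathbb R^d)$ is an isomorphism for large $n$. The Künneth theorem now shows that $H_i(B(Y))$ is good.

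For the inductive step, apply Lemma 2.1 to a nonmaximal simplex $\sigma\subset Y$. The map $\psi_{v,\tau}$ preserves each $B^{\le m}$. Consider the self-map
$$(e,\xi)\longmapsto\Bigl(e,\ \xi\cup\bigl\{(z,\max(\eta_v(e),\eta_v(\xi))+1)\bigr\}\Bigr)$$
of $(E_m,E_m')\times B(Y-\sigma)$. It preserves $(\Omega,\Omega-Z)$ and corresponds to $\psi_{v,\tau}$ under union. By linear interpolation of heights, it is homotopic to $\mathrm{id}\times\psi_{v,\tau}$. So the isomorphisms of Lemma 2.1 respect the operators.

Since $\sigma$ is not maximal, only $m\le i$ contributes in degree $i$. Thus $H_i(B(Y))$ has a finite filtration whose quotients are subquotients of finite sums of shifts of the modules $H_r(B(Y-\sigma))$. It is therefore good.

Take $Y=U$. Each $x_{v,\tau}$ is some $x_a$, and every $x_a$ occurs. If $\tau$ and $\tau'$ share an edge containing $v$, then $x_{v,\tau}=x_{v,\tau'}$. Any two maximal simplices in one component of $U$ are joined by a chain of maximal simplices in which consecutive terms share an edge. So if $j(a)=j(b)$, then $x_a-x_b$ is a sum of commuting nilpotent operators. ∎

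## 4. A chain model

Let $\mathcal A_v$ be the space of pairs $(\ell,\xi)$, where $\ell\ge0$ and $\xi$ is a finite subset of $L_v\times(0,\ell)$. Stacking the second factor above the first makes it a topological monoid. Embed $L_v$ in $\mathcal A_v$ by $z\mapsto(2,\{(z,1)\})$. Let
$$\mathcal M=\{(\ell,\xi)\in\mathbb R^V\times B(U):\ \ell_v>\eta_v(\xi)\text{ for all }v\}.$$
The projection $\mathcal M\to B(U)$ is a homotopy equivalence, with section $\ell_v=\eta_v(\xi)+1$.

An element $(\ell',\xi')\in\mathcal A_v$ acts on the right of $\mathcal M$: it inserts $\xi'$ with heights raised by $\ell_v$, and adds $\ell'$ to $\ell_v$. The actions at different vertices commute strictly.

Let $A_v=C_*(\mathcal A_v)$ and $M=C_*(\mathcal M)$ be the singular chain complexes. With the shuffle product, $M$ is a right dg module over $A=\bigotimes_vA_v$. A branch $a$ at $v$ gives a class $x_a\in H_0(A_v)$, which acts on $H_*(M)=H_*(B(U))$ as in §3.

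Choose representing cycles $\hat y\in C_*(L_v)\subset A_v$, depending linearly on $y\in\widetilde H_*(L_v)$. Define the left dg $A_v$-module
$$N_v=A_v\ \oplus\ \bigl(A_v\otimes\{e_y:y\in\widetilde H_*(L_v)\}\bigr),\qquad\partial e_y=\hat y .$$
Here $e_y$ is linear in $y$, and has degree $|y|+1$ and weight one. For $W\subset V$, put
$$K(W)=M\otimes_A\Bigl(\bigotimes_{v\in W}A_v\otimes\bigotimes_{v\notin W}N_v\Bigr).$$

**Lemma 4.1.** *There is an isomorphism $H_*(K(W))\cong H_*(B(X-W))$ preserving degree and weight.*

*Proof.* Let $C_v=(L_v\times[1,\infty])/(L_v\times\{\infty\})$, with apex $v$. For $I\subset V-W$, define
$$g_I:\mathcal M\times\prod_{v\in I}C_v\longrightarrow B(X-W)$$
by adding, for each coordinate $(z_v,r_v)\in C_v$, a particle at $(z_v,\ell_v+r_v)$. On the face $r_v=1$, this map is the action of $z_v\in\mathcal A_v$ followed by $g_{I-v}$.

Choose chains $\varepsilon_y\in C_*(C_v)$, linear in $y$, with $\partial\varepsilon_y=\hat y$. By the description of the faces, and by associativity and symmetry of the shuffle product,
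$$m\otimes\bigotimes_{v\in I}e_{y_v}\longmapsto(g_I)_*\Bigl(m\times\prod_{v\in I}\varepsilon_{y_v}\Bigr)$$
is a chain map $K(W)\to C_*(B(X-W))$.

Filter the source by $|I|$. Filter the target by the open sets $B^{(r)}$ of configurations occupying at most $r$ vertices. The chain map respects these finite filtrations. On the homology of the $r$-th quotients it is the map
$$\bigoplus_{|I|=r}H_*(\mathcal M)\otimes\bigotimes_{v\in I}H_*(C_v,C_v-v)\longrightarrow H_*(B^{(r)},B^{(r-1)})\tag{6}$$
induced by the $g_I$.

The set $B^{(r)}-B^{(r-1)}$ is the disjoint union of the relatively closed sets $Z_I$ of configurations whose set of occupied vertices is $I$. Restrict $g_I$ to the section $\ell_v=\eta_v(\xi)+1$ and to the open cones $r_v>1$. This restriction is an open embedding onto a neighborhood of $Z_I$; its inverse separates off the unique highest particle at each $v\in I$. By excision, (6) is an isomorphism. So the chain map is a quasi-isomorphism. ∎

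## 5. Stabilization at a local cut vertex

Fix a vertex $v$. We use the same letter for a class in $H_*(L_v)$ and its image in the algebra $H_*(A_v)$. Let $\mathcal I\subset H_*(A_v)$ be the **left** ideal generated by the differences $x_a-x_b$.

**Lemma 5.1.** *The classes $x_a$ commute with one another. Let $a$ be a branch and $y\in H_{>0}(a)$.*

*(a) The class $y$ commutes with $x_b$ for every branch $b\ne a$.*

*(b) The class $w=yx_a-x_ay$ commutes with every $x_b$, including $x_a$.*

*(c) If $b\ne a$, then $(x_a-x_b)^2y\in\mathcal I$.*

*Proof.* Configurations lying over disjoint subsets of $L_v$ can slide vertically past each other. Explicitly,
$$\bigl(\ell+\ell',\ (\xi+\theta\ell')\cup(\xi'+(1-\theta)\ell)\bigr),\qquad 0\le\theta\le1,$$
is a homotopy between the two products of $(\ell,\xi)$ and $(\ell',\xi')$. So classes supported over disjoint subsets commute in the graded sense. This proves the first assertion, (a), and (b) for $b\ne a$.

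For the remaining case of (b), assume $y\ne0$ and choose distinct points $z,z'\in a$. After subdivision, $y$ is represented by $y'+y''$, where the chain $y'$ avoids $z'$ and the chain $y''$ avoids $z$. Then $\partial y''=-\partial y'$ avoids both points.

Let $\Phi$ be the chain homotopy that slides a particle over $L_v-z$ past a particle over $z$. It shows that $y''z-zy''$ differs from $\pm\Phi(\partial y'')$ by a boundary. Hence $w$ is represented by
$$y'z-zy'\pm\Phi(\partial y'').$$
This cycle is supported over $L_v-z'$. So $w$ commutes with the class of $z'$, which is $x_a$.

For (c), put $u=x_a-x_b$. By (a) we have $yu-uy=w$, and by (b) we have $uw=wu$. Expanding gives
$$u^2y=(2uy-yu)\,u\in\mathcal I.\qquad∎$$

Below, a hat denotes a chosen representing cycle in $A_v$.

**Lemma 5.2.** *Let $f$, and $f_a$ for each branch $a$, be homogeneous polynomials of degree $N$ in the $x_b$. Suppose $yf-f_ay\in\mathcal I$ for all $a$ and all $y\in H_{>0}(a)$. Then $N_v$ has an $A_v$-linear chain endomorphism $T$, of degree $0$ and weight $N$, such that*
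$$T(1)=\hat f,\qquad T(e_u)\in\hat fe_u+A_v,\qquad T(e_y)\in\hat f_ae_y+A_v+\sum_uA_ve_u .$$
*Here $u$ ranges over $\widetilde H_0(L_v)$ and $y$ over $H_{>0}(a)$.*

*Proof.* It suffices to define $T$ on a homogeneous basis so that $\partial T(e_y)=\hat y\hat f$ for each basis element $y$ of $\widetilde H_*(L_v)$.

For $u$ in a basis $\{u_r\}$ of $\widetilde H_0(L_v)$, write $\hat u\hat f-\hat f\hat u=\partial\alpha$ and set $T(e_u)=\hat fe_u+\alpha$. For $y$ in a basis of $H_{>0}(a)$, the hypothesis gives
$$\hat y\hat f=\hat f_a\hat y+\sum_r\zeta_r\hat u_r+\partial\alpha,$$
where the $\zeta_r$ are cycles of degree $|y|$. Set $T(e_y)=\hat f_ae_y+(-1)^{|y|}\sum_r\zeta_re_{u_r}+\alpha$. ∎

Now let $v$ be a local cut vertex and let $N\ge2$. For each branch $b$, choose another branch $b'\ne b$. We define two kinds of operators on $N_v$.

**The operators $T_b$.** Apply Lemma 5.2 with
$$f=x_b^N,\qquad f_a=x_b^N\quad(a\ne b),\qquad f_b=x_{b'}^N+(x_b-x_{b'})^N.$$
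For $a\neq b$ the hypothesis holds by Lemma 5.1(a). For $y\in H_{>0}(b)$ we have, modulo $\mathcal I$,
$$yx_b^N\equiv yx_{b'}^N=x_{b'}^Ny\equiv f_by .$$
The last step uses Lemma 5.1(c) and $N\geq2$.

**The operators $D_{ab}$.** For $a\ne b$, apply Lemma 5.2 with all the polynomials equal to $f=(x_a-x_b)^2$. The hypothesis holds because $yf\in\mathcal I$ by definition, and $fy\in\mathcal I$ by Lemma 5.1(a) or (c).

All these operators preserve the filtration
$$A_v\ \subset\ A_v+\sum_uA_ve_u\ \subset\ N_v .$$
They also preserve each dg submodule $N_v^{ab}=A_v\oplus A_ve_{x_a-x_b}$, for $a\neq b$.

It follows that $N_v$, $N_v^{ab}$ and $N_v/N_v^{ab}$ have finite invariant filtrations whose quotients are shifted copies of $A_v$. On each copy the operators act by right multiplication by cycles representing polynomials. The polynomial for $D_{ab}$ is always $(x_a-x_b)^2$. The family of polynomials for the $T_b$ is either
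$$\{x_b^N\}_b\qquad\text{or}\qquad\{x_b^N\}_{b\ne a}\cup\{x_{a'}^N+(x_a-x_{a'})^N\}\ \text{ for some }a.\tag{7}$$
Each family in (7) has the origin as its only common zero over $\bar k$. So the polynomial ring on the branches at $v$ is a finite module over the subring that the family generates.

## 6. Proof of Theorem 2

Fix $W\subset V$ and $N\ge2$. Call a vertex *special* if it lies in $W$ or is a local cut vertex. Assume that there is a special vertex.

Then every component of $U$ is $j(a)$ for some branch $a$ at a special vertex. Indeed, suppose that a component is adjacent only to nonspecial vertices. Their links are connected, so the closure of the component is open in $X$. It is therefore all of $X$, and no vertex is special, a contradiction.

At a local cut vertex outside $W$, use the operators $T_b$ of §5, together with the $D_{ab}$ if $N=2$. At $v\in W$, let $T_b$ be right multiplication on $A_v$ by a cycle representing $x_b^N$. These operators make $K(W)$ a complex of graded modules over the free associative algebra $F$ on this finite set of symbols. Let $S$ be the commutative polynomial ring on the same symbols, all of weight $N$. Put $R=k[x_j:j\in J]$.

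Call a graded $k$-algebra homomorphism $\varphi:S\to R$ *admissible* if $R$ is finite over $\varphi(S)$ and $\varphi(D_{ab})=(x_{j(a)}-x_{j(b)})^2$ for each symbol $D_{ab}$.

Call a graded $F$-module *tame* if it has a finite filtration in which each quotient is a subquotient of some $\varphi^*E$. Here $\varphi$ is admissible and $E$ is a finitely generated graded $R$-module; both may vary with the quotient. Tame modules are closed under subquotients and extensions. The quotients in such a filtration are finitely generated $S$-modules. So, by the Hilbert–Serre theorem, the Hilbert series of a tame module is a polynomial divided by a power of $1-t^N$.

**Lemma 6.1.** *Each $H_i(K(W))$ is tame. This remains true if some factors $N_v$ at local cut vertices are replaced by modules $N_v^{ab}$ or $N_v/N_v^{ab}$.*

*Proof.* Use the filtrations of §5 at local cut vertices, and the filtration $A_v\subset N_v$ at nonspecial vertices. They split as filtrations of graded $A_v$-modules. So they give a finite $F$-invariant filtration of the complex whose quotients are shifted copies of $M$. On the homology of each copy, the generators of $F$ act as polynomials in the $x_a$.

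Let $\mathfrak n$ be the ideal generated by the $x_a-x_b$ with $j(a)=j(b)$. By Lemma 3.1, the $\mathfrak n$-adic filtration of $H_r(M)$ is finite, and its quotients are finitely generated $R$-modules. On them $F$ acts through a homomorphism $\varphi:S\to R$.

The variables at special vertices generate $R$, so (7) shows that $\varphi$ is admissible. The lemma follows from the long exact sequences of the filtration. ∎

**Proposition 6.2.** *If $W\ne\emptyset$ or $X$ has a local cut vertex, then $b_i(B_n(X-W))$ is eventually polynomial in $n$.*

*Proof.* Apply Lemmas 4.1 and 6.1, first with $N=2$ and then with $N=3$. The series $P_{X-W,i}(t)$ is rational, and each of its poles satisfies both $t^2=1$ and $t^3=1$. So its only possible pole is $t=1$. ∎

Taking $W=\emptyset$ proves Theorem 2(a).

*Proof of Theorem 2(b).* All vertex links are connected, so $U$ is connected. Fix a vertex $v$, and let $x$ be the class of its unique branch. By Lemma 3.1, each $H_r(M)$ is finitely generated over $k[x]$.

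The right dg $A_v$-module $K(\{v\})$ has a finite filtration with shifted copies of $M$ as quotients. So its homology $H$ is finitely generated over $k[x]$ in each degree. Choose $n_0$ such that $x$ is bijective from weight $n$ to weight $n+1$ of $H_{\le i}$ for all $n\ge n_0$.

The subcomplex $K(\{v\})\subset K(\emptyset)$ gives a long exact sequence. Up to sign, its connecting map is
$$\mu:H\otimes\widetilde H_*(L_v)\to H,\qquad m\otimes y\mapsto my.$$
Put $w_y=yx-xy$. Lemma 5.1(b) gives
$$(mx^r)y=(myx-r\,mw_y)\,x^{r-1}\qquad(r\ge1).$$
Let $m$ range over weight $n_0$. In degrees at most $i$, this identifies $\mu$ on the weight $n_0+r$ part of $H$ with a matrix $\mu_0-r\mu_1$, where $\mu_0$ and $\mu_1$ are independent of $r$.

In characteristic zero, the rank of this matrix is constant for large $r$. In characteristic $p$, it depends only on $r$ modulo $p$. The long exact sequence proves (b). The last assertion of Theorem 2 follows by multiplying over components. ∎

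## 7. Proof of Theorem 3

By Theorem 2(b), we may assume that $X$ has a local cut vertex. Take the rings $F$ and $S$ of §6 for $W=\emptyset$ and $N=2$. Fix $i$ and put $\Delta=\Delta_i$.

**Step 1: multiplicities.** Let $E$ be a tame module, filtered with finitely generated graded $S$-modules $E_r$ as quotients. For a prime $\mathfrak p\subset S$, put
$$\operatorname{len}_{\mathfrak p}E=\sum_r\operatorname{length}_{S_{\mathfrak p}}(E_r)_{\mathfrak p}\in\mathbb N\cup\{\infty\}.$$
By the Schreier refinement theorem, this is independent of the filtration. It is additive in short exact sequences.

Suppose that $\operatorname{len}_{\mathfrak p}E\ne0$ implies $\dim S/\mathfrak p\le\Delta$. Then the Hilbert series of $E$ has a pole of order at most $\Delta$ at $1$. Taking a graded prime filtration of each $E_r$ gives
$$e(E):=\lim_{t\to1}(1-t)^\Delta\operatorname{Hilb}_E(t)=\sum_{\mathfrak p}\operatorname{len}_{\mathfrak p}(E)\,e(S/\mathfrak p),\tag{8}$$
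where the sum is over homogeneous primes with $\dim S/\mathfrak p=\Delta$.

**Step 2: the primes that occur.** If $\operatorname{len}_{\mathfrak p}E\ne0$, then by lying over, $\mathfrak p=\varphi^{-1}(\mathfrak q)$ for an admissible $\varphi$ and a prime $\mathfrak q\subset R$. Call such primes $\mathfrak p$ *admissible*. They satisfy $\dim S/\mathfrak p=\dim R/\mathfrak q$ and
$$D_{ab}\in\mathfrak p\iff x_{j(a)}-x_{j(b)}\in\mathfrak q.$$
Let $W(\mathfrak p)$ be the set of vertices at which some $D_{ab}$ lies outside $\mathfrak p$.

For any $W$, the components of $X-W$ define a partition of $J$. It is generated by the relations $j(a)\sim j(b)$, for branches $a,b$ at a common vertex outside $W$. Let $\mathfrak q_W\subset R$ be generated by the corresponding differences of variables. This is a prime ideal with $\dim R/\mathfrak q_W=c(W)$. A reduced set is determined by its partition: it is the set of vertices having two inequivalent branches.

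By definition, $\mathfrak q\supset\mathfrak q_{W(\mathfrak p)}$. This has three consequences.

1. The set $W(\mathfrak p)$ is reduced.
2. We have $\dim S/\mathfrak p\le c(W(\mathfrak p))$.
3. If equality holds, then $\mathfrak q=\mathfrak q_{W(\mathfrak p)}$. In that case $D_{ab}\notin\mathfrak p$ whenever $j(a)$ and $j(b)$ lie in different components of $X-W(\mathfrak p)$.

**Step 3: comparison with punctured complexes.** A *marking* $\omega$ is a set $W$ of local cut vertices, together with a pair of distinct branches $a_v,b_v$ at each $v\in W$. Let $K_\omega$ be obtained from $K(\emptyset)$ by replacing $N_v$ with $N_v/N_v^{a_vb_v}$ for each $v\in W$.

The module $N_v/N_v^{a_vb_v}$ is free over $A_v$ on cycles, with generating series $t\,q_v(s)$. By Lemma 4.1, the Poincaré series of $H_*(K_\omega)$ is therefore
$$t^{|W|}\,P_{X-W}(s,t)\prod_{v\in W}q_v(s).\tag{9}$$
In particular, $H_i(K_\omega)=0$ if $\gamma(W)>i$.

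We claim that if $\omega'$ extends $\omega$, and $D_{ab}\notin\mathfrak p$ for each added pair $(a,b)$, then
$$\operatorname{len}_{\mathfrak p}H_i(K_\omega)=\operatorname{len}_{\mathfrak p}H_i(K_{\omega'}).\tag{10}$$

It suffices to add one pair $(a,b)$ at one vertex $v$. The kernel $K'$ of the surjection $K_\omega\to K_{\omega'}$ has the factor $N_v^{ab}$ at $v$. Let $K''\subset K'$ be the subcomplex with the factor $A_v$ instead. Then $K'/K''$ is a shift of $K''$, and the connecting map is, up to sign, right multiplication by $u=x_a-x_b$.

So $H_*(K')$ is an extension of $\ker u$ by $\operatorname{coker}u$. On both, $D_{ab}$ acts as $u^2$, hence as zero. Thus $D_{ab}^2$ annihilates each tame module $H_r(K')$, and so $\operatorname{len}_{\mathfrak p}H_r(K')=0$ for all $r$. The long exact sequence proves (10).

**Step 4: the upper bound.** Let $\omega$ be a marking of $W$, and suppose $\operatorname{len}_{\mathfrak p}H_i(K_\omega)\ne0$. Extend $\omega$ to $W\cup W(\mathfrak p)$, using pairs with $D_{ab}\notin\mathfrak p$ at the new vertices. By (9) and (10), $\gamma(W\cup W(\mathfrak p))\le i$. Hence
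$$\dim S/\mathfrak p\le c(W(\mathfrak p))\le c(W\cup W(\mathfrak p))\le\Delta.\tag{11}$$
So, for every marking $\omega$, the Hilbert series of $H_i(K_\omega)$ has a pole of order at most $\Delta_i$ at $1$. This holds for every $i$. For the empty marking, together with Theorem 2, it gives $b_i(B_nX)=O(n^{\Delta_i-1})$.

**Step 5: the leading term.** Assume $\Delta\ge2$. For each $W\in\mathcal W_i$, choose a marking $\omega(W)$ in which the two branches of each pair lead into different components of $X-W$. Let $\mathfrak p$ be admissible with $\dim S/\mathfrak p=\Delta$.

* If $\operatorname{len}_{\mathfrak p}H_i(K(\emptyset))\ne0$, then $W(\mathfrak p)\in\mathcal W_i$, by Steps 2 and 4.
* If $\operatorname{len}_{\mathfrak p}H_i(K_{\omega(W)})\ne0$, then $W(\mathfrak p)=W$. Indeed, by (11), the partitions of $W$, $W(\mathfrak p)$ and $W\cup W(\mathfrak p)$ all have $\Delta$ blocks. The last refines the other two, so all three agree. Both $W$ and $W(\mathfrak p)$ are reduced, so they are equal.
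* If $W(\mathfrak p)=W\in\mathcal W_i$, then $\operatorname{len}_{\mathfrak p}H_i(K(\emptyset))=\operatorname{len}_{\mathfrak p}H_i(K_{\omega(W)})$, by the third consequence in Step 2 and by (10).

By (8) and (9), these facts give
$$\lim_{t\to1}(1-t)^\Delta P_{X,i}(t)=\sum_{W\in\mathcal W_i}\lim_{t\to1}(1-t)^\Delta\,[s^i]\Bigl(P_{X-W}(s,t)\prod_{v\in W}q_v(s)\Bigr).\tag{12}$$

Fix $W\in\mathcal W_i$, which is nonempty. Let $Y$ be one of the $\Delta$ components of $X-W$. It is obtained from the connected subcomplex $\overline Y$ by deleting a nonempty set of vertices. So $b_r(B_nY)$ is eventually polynomial, by Proposition 6.2.

Let $r\le i-\gamma(W)$. By (9) and Step 4 in degree $r+\gamma(W)$, the series $P_{X-W,r}$ has a pole of order at most $\Delta$ at $1$. The Künneth theorem, using only $H_0$ for the other components, gives the coefficientwise inequality
$$P_{X-W,r}(t)\ge(1-t)^{1-\Delta}P_{Y,r}(t).$$
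So $P_{Y,r}$ has at most a simple pole, and $b_r(B_nY)$ is eventually a constant $\beta_r(Y)$. Substituting $P_{X-W}=\prod_YP_Y$ in (12) shows that its left side is the number $C_i$ of (3). With Theorem 2(a), this gives the asymptotic formula.

If $\Delta_i>\Delta_{i-1}$, then every $W\in\mathcal W_i$ has $\gamma(W)=i$. Also $\beta_0(Y)=1$, because unordered configuration spaces of connected polyhedra are connected. So (3) reduces to the sum in (4). This sum is positive because $\mathcal W_i$ is nonempty: an inclusion-minimal set attaining $\Delta_i$ is reduced.

For the last assertion, note that $\Delta_0=1$ and $b_0(B_nX)=1$. If $\Delta_i\ge2$, apply (4) at the least $r$ with $\Delta_r=\Delta_i$. This gives the lower bound, and Step 4 gives the upper bound. ∎

*Proof of Corollary 4.* No set of essential vertices disconnects $X$ exactly when $\Delta_i=1$ for all $i$. By Theorem 3, this holds exactly when every sequence $b_i(B_nX)$ is bounded. Over $\mathbb Q$, Theorem 2 shows that bounded sequences of Betti numbers are eventually constant. ∎

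## 8. Proof of Proposition 5

Let $k=\mathbb Q$. Let $C$ be a solid triangle with its three vertices identified to a point $o$. Let $X$ be a triangulation of $C\times[0,1]^2$, and put $Y=C\times(0,1)^2$. Shrinking the square shows that $B(X)\simeq B(Y)$. Apply Lemma 2.1 with $\Sigma=\{o\}\times(0,1)^2$, taking all of $Y$ as the product neighborhood.

The link of $o$ consists of three arcs, so $H_*(C,C-o)$ is $\mathbb Q^2$ in degree one. By (2), the Poincaré series of $\bigoplus_mH_*(E_m,E_m')$ is
$$G(s,t)=\prod_{m\ge1}(1+s^{2m-1}t^m)^{\nu_m}.$$
Here $\nu_m$ is the dimension of the length $m$ part of the free Lie algebra on two even generators, so $1\le\nu_m\le2^m$.

Let $C'\subset C$ be the image of the boundary of the triangle, and put $Y'=(C-C')\times(0,1)^2\cong\mathbb R^4$. Shrinking the triangle shows that $B(Y')\to B(Y-\Sigma)$ is a homotopy equivalence. The map $H_*(C')\to H_*(C,C-o)$ is onto. Since coinvariants are exact over $\mathbb Q$, so is
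$$H_*\bigl(F_m(\Sigma)\times_{S_m}(C')^m\bigr)\longrightarrow H_*(E_m,E_m').$$

The space $\bigl(F_m(\Sigma)\times_{S_m}(C')^m\bigr)\times B(Y')$ lies in $\Omega$. Lemma 2.1 therefore shows that $H_*(B^{\le m})\to H_*(B^{\le m},B^{\le m-1})$ is onto for every $m$. The long exact sequences of the filtration break into short exact sequences, and
$$P_X=P_{\mathbb R^4}\,G=\frac{1+s^3t^2}{1-t}\prod_{m\ge1}(1+s^{2m-1}t^m)^{\nu_m}.$$

The product $G$ converges to a holomorphic function on the connected domain $|s^2t|<1/2$. Within this domain it vanishes on each of the distinct irreducible curves $s^{2m-1}t^m=-1$. Each curve meets the domain in infinitely many points, namely $(s,t)=(-z^m,z^{1-2m})$ for $0<|z|<1/2$.

If $G$ were algebraic, it would satisfy an equation $\sum_ra_r(s,t)G^r=0$ with polynomial coefficients and $a_0\ne0$. Then $a_0$ would vanish on infinitely many distinct irreducible curves, which is impossible. So $G$, and hence $P_X$, is transcendental. ∎

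## References

[ADK1] B. H. An, G. C. Drummond-Cole, B. Knudsen, *Subdivisional spaces and graph braid groups*, Doc. Math. 24 (2019).

[ADK2] B. H. An, G. C. Drummond-Cole, B. Knudsen, *Edge stabilization in the homology of graph braid groups*, Geom. Topol. 24 (2020); arXiv:1806.05585.

[ADK3] B. H. An, G. C. Drummond-Cole, B. Knudsen, *Asymptotic homology of graph braid groups*, Geom. Topol. 26 (2022); arXiv:2005.08286.

[Ba] Y. Baryshnikov, *Euler characteristics of exotic configuration spaces*, Sém. Lothar. Combin. 84B (2020).

[BCT] C.-F. Bödigheimer, F. Cohen, L. Taylor, *On the homology of configuration spaces*, Topology 28 (1989).

[CP] F. Cantero, M. Palmer, *On homological stability for configuration spaces on closed background manifolds*, Doc. Math. 20 (2015).

[Ch] T. Church, *Homological stability for configuration spaces of manifolds*, Invent. Math. 188 (2012).

[Co] F. Cohen, *The homology of $\mathcal C_{n+1}$-spaces*, in *The Homology of Iterated Loop Spaces*, Lecture Notes in Math. 533, Springer, 1976.

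[Ga] Ś. R. Gal, *Euler characteristic of the configuration space of a complex*, Colloq. Math. 89 (2001); arXiv:math/0202143.

[Ha] L. Hainaut, *The Euler characteristic of configuration spaces*, arXiv:2009.11670.

[Hi] Z. Himes, *Secondary homological stability for unordered configuration spaces*, arXiv:2103.00672.

[KM] A. Kupers, J. Miller, *Sharper periodicity and stabilization maps for configuration spaces of closed manifolds*, Proc. Amer. Math. Soc. 144 (2016).

[Mc] D. McDuff, *Configuration spaces of positive and negative particles*, Topology 14 (1975).

[Na] R. Nagpal, *FI-modules and the cohomology of modular representations of symmetric groups*, arXiv:1505.04294.

[Ra] E. Ramos, *Stability phenomena in the homology of tree braid groups*, Algebr. Geom. Topol. 18 (2018).

[RW] O. Randal-Williams, *Homological stability for unordered configuration spaces*, Q. J. Math. 64 (2013).

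[Se] G. Segal, *The topology of spaces of rational functions*, Acta Math. 143 (1979).

[Sw] J. Świątkowski, *Estimates for homological dimension of configuration spaces of graphs*, Colloq. Math. 89 (2001).

[To] P. Tosteson, *Lattice spectral sequences and cohomology of configuration spaces*, arXiv:1612.06034.
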